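# Matrix Sensing: No Statistical–Computational Gap for Any Spectrum in Large Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A large matrix is to be estimated from Gaussian measurements whose number is proportional to its number of entries. For vectors, such problems can have a *hard phase*, in which the best known polynomial-time algorithms miss the Bayes risk. For matrices with a rotation-invariant prior, the examples solved numerically show no hard phase. We prove that there is none, for every spectrum, every sampling ratio and every log-concave measurement channel. One polynomial-time algorithm, which is told nothing about the spectrum, comes within any fixed $\varepsilon$ of the Bayes risk of an oracle who knows it. The reason is a monotonicity property of nonlinear shrinkage: the gaps between the expected eigenvalues of a noisy matrix widen as the signal grows.

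KEY WORDS: Large-dimensional asymptotics, matrix sensing, nonlinear shrinkage, rotation equivariance.

## 1 Introduction

This paper answers three questions about estimating a large matrix from random measurements: 1) what is the smallest achievable error; 2) can it be reached in polynomial time; and 3) must the spectrum be known in advance? The matrix may have full rank, and the measurements may be noisy, quantized or binary.

For vectors with independent coordinates, the second question is believed to have a negative answer in general. The Bayes risk and the error of message passing solve the same fixed-point equation, and when that equation has several solutions the algorithm can stop at the wrong one (Krzakala et al., 2012; Barbier et al., 2019). The known remedy redesigns the measurements and uses the prior (Donoho et al., 2013).

Maillard et al. (2024) and Erba et al. (2025) study the matrix problem as a model of wide quadratic neural networks and of sequence regression. For particular priors, they predict the Bayes risk by the replica method, and their numerical solutions show no gap between it and message passing. Xu et al. (2025) prove the predicted formula for a class of priors with convex potentials. That formula is a variational problem, and their theorem says nothing about algorithms. To our knowledge, the absence of a gap has not been proved for these priors, let alone for all rotation-invariant ones.

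We use rotation-equivariant nonlinear shrinkage, following Ledoit and Wolf (2015). They describe the sample eigenvalues *individually* by a nonrandom function of the population spectrum, called QuEST. They regularize the observed spectrum by least squares and insert the result into an oracle shrinkage formula. Both steps have analogues under additive noise, where the oracle shrinkage turns out to be the derivative of the QuEST function.

Our first contribution is the resulting monotonicity theorem: for every spectrum, the signal-to-noise ratio times the optimal denoising error is asymptotically nondecreasing. This leaves the fixed-point equation with a single solution.

Our second contribution is a polynomial-time algorithm that reaches this solution without knowing the spectrum.

Our third contribution is the matching lower bound. It requires no condition on the spectrum and excludes no sampling ratio.

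Section 2 states the monotonicity results, Section 3 constructs the shrinkage estimator, and Section 4 treats matrix sensing. Section 5 gives examples and Section 6 concludes. All proofs are in the appendix.

## 2 Monotonicity of the Spectrum

### 2.1 Asymptotic Framework

Let $\mathbb M$ be either the space of real symmetric $n\times n$ matrices, in which case $m:=n$, or the space of real $m\times n$ matrices with $m\le n$. It carries the inner product $\langle A,B\rangle:=\operatorname{Tr}(A'B)$, the norm $\|\cdot\|$, and the corresponding standard Gaussian law. Its dimension $D$ satisfies $D\ge n$ and $m\le 2D/n$.

*Rotations* are the maps $Y\mapsto UYV'$ with $U,V$ orthogonal, and $V=U$ in the symmetric case. The *spectrum* $\lambda(Y)\in\mathbb R^m$ lists the eigenvalues (symmetric case) or singular values (rectangular case) in increasing order. The cone of all spectra is $\mathcal C$. If $Y=U\operatorname{Diag}(\lambda(Y))V'$, we write $[p]_Y:=U\operatorname{Diag}(p)V'$.

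- **(A1)** The sample size $N$ satisfies $N/D\to\alpha\in(0,\infty)$ as $n\to\infty$.
- **(A2)** The signal $x\in\mathbb M$ is nonrandom, with $\|x\|=1$.
- **(A3)** One observes i.i.d. pairs $(A_i,y_i)$, $i\le N$. Here $A_i$ is standard Gaussian in $\mathbb M$, and given $A_i$, the response $y_i$ has a known density $P(\cdot\mid\langle A_i,x\rangle)$ with respect to a fixed $\sigma$-finite measure.
- **(A4)** For each $y$, the function $z\mapsto P(y\mid z)$ is log-concave. For $z\sim N(0,1)$, the mutual information $I(z;y)$ is finite and $\mathbb E[z\mid y]$ is not almost surely zero.

Let $X$ be a uniformly random rotation of $x$. Let $\mathrm{MMSE}_n$ be the Bayes risk, under the loss $\|\cdot\|^2$, when $x$ is replaced by $X$ in (A3). This is the risk of an oracle who knows the spectrum. No estimator has smaller worst-case risk over the rotations of $x$.

### 2.2 Individual Eigenvalues: a Finite-Sample QuEST Function

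Let $Z$ be standard Gaussian in $\mathbb M$, and define
$$Q(t):=\mathbb E\,\lambda(tx+Z),\qquad t\ge0 .$$
The *gaps* of $p\in\mathbb R^m$ are given by a list $\mathcal L$ of $D-m$ linear forms. In the symmetric case these are $p_j-p_i$ for $i<j$. In the rectangular case they are $p_j\pm p_i$ for $i<j$, together with $n-m$ copies of each $p_i$.

**Theorem 2.1.** *For every $x\in\mathbb M$ and $\ell\in\mathcal L$, the function $t\mapsto\ell(Q(t))$ is nondecreasing.*

### 2.3 The Optimal Denoising Error

For $r>0$, define
$$M_n(r):=\mathbb E\big\|X-\mathbb E[X\mid\sqrt{rD}\,X+Z]\big\|^2 .$$
This function is nonincreasing and at most $\min\{1,1/r\}$. Throughout, $C$ denotes absolute constants.

**Theorem 2.2.** *For every unit vector $x\in\mathbb M$ and all $0<r\le r'$,*
$$rM_n(r)\le r'M_n(r')+Cn^{-1/8}.$$

**Remark 2.1.** The analogous statement for independent coordinates is false. For a prior on $\{-1,1\}$, the product of signal-to-noise ratio and error rises and then decays to zero, and such a decrease is what permits several fixed points. Theorem 2.2 rules it out even when $x$ has only two distinct eigenvalues. ∎

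## 3 Matrix Denoising

### 3.1 Oracle Shrinkage

Let $Y=tx+Z$. Among estimators $[d]_Y$ of $tx$, the best takes $d$ to be the diagonal of $U'(tx)V$. This is the counterpart of the oracle of Ledoit and Wolf (2015), and its mean is $t\,dQ/dt$.

On $\Omega:=\{p:\ell(p)>0\text{ for all }\ell\in\mathcal L\}$, define the concave function $W$ and its gradient by
$$W(p):=\sum_{\ell\in\mathcal L}\log\ell(p),\qquad \xi:=\nabla W .$$
Integration by parts, as in Stein (1986), suggests approximating the oracle by $\lambda-\xi(\lambda)$. This is unstable, because observed eigenvalues can nearly collide.

### 3.2 Nonlinear Shrinkage Estimator

We therefore regularize the observed spectrum first. For $h>0$, let
$$p_h(\lambda):=\arg\min_{p\in\Omega}\Big\{\frac{|p-\lambda|^2}{2h}-W(p)\Big\},\qquad f_h(\lambda):=\xi(p_h(\lambda)).$$
Then set
$$F_h(Y):=[f_h(\lambda(Y))]_Y,\qquad \eta_h(Y):=Y-F_h(Y).$$
Computing $\eta_h$ takes one spectral decomposition and one strongly convex minimization in $m$ variables.

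**Theorem 3.1.** *For $n^{-3/8}\le h\le1$, $r>0$, $t=\sqrt{rD}$ and every unit vector $x$,*
$$\mathbb E\|\eta_h(tx+Z)/t-x\|^2\le M_n(r)+Ch^{1/3}/r .$$

Asymptotically optimal spectral denoisers are known for convergent spectra (Bun et al., 2016; Troiani et al., 2022; Pourkamali et al., 2024). Theorem 3.1 serves here as a tool, because we need uniformity in $x$.

## 4 Matrix Sensing

### 4.1 The Fixed-Point Equation

For $v\in(0,1]$, write $z=\omega+\sqrt v\,w$ with independent $\omega\sim N(0,1-v)$ and $w\sim N(0,1)$, and let $y\sim P(\cdot\mid z)$. Define
$$g_v(y,\omega):=\frac{\mathbb E[z\mid y,\omega]-\omega}{v},\qquad J(v):=\mathbb E g_v^2,\qquad K(v):=vJ(v),\qquad H(v):=I(z;y\mid\omega).$$

**Lemma 4.1.** *Under (A4), $g_v$ is $(1/v)$-Lipschitz in $\omega$, and $J$ is positive, continuous and nonincreasing. Moreover, $K$ is strictly increasing with $K(0+)=0$, and $H(v)=\frac12\int_0^vJ$.*

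The fixed-point equation is $v=M_n(\alpha J(v))$. With $r=\alpha J(v)$, it reads
$$rM_n(r)=\alpha K(v).$$
As $v$ grows, the right side increases strictly. By Theorem 2.2, the left side asymptotically does not increase. So the solution is unique in the limit. For finite $n$, let
$$v_n^*:=\sup\{v\in(0,1]:v\le M_n(\alpha J(v))\},\qquad\sup\emptyset:=0 .$$

### 4.2 The Algorithm

Fix $\varepsilon\in(0,1)$, an integer $T$, and $\kappa,h>0$. Put
$$v_j:=1-j/T,\qquad c_j:=\sqrt{1-v_j},\qquad J_j:=J(v_j),\qquad r_j:=\frac{\alpha J_j^2}{J_j+\kappa^2}.$$
Set aside $T$ blocks of $n_0:=\lfloor\sqrt N\rfloor$ observations. From here on, $N$, $y$ and the map $A:\mathbb M\to\mathbb R^N$ refer to the remaining observations. Start from a uniformly random unit vector $x_0$. For $j=0,1,\dots$, as long as $v_j\ge\varepsilon$, do the following.

1. Let $b_j\in\operatorname{span}(u_0,\dots,u_{j-1})$ solve $\langle b_j,u_k\rangle=\langle x_j,R_k\rangle-NJ_kc_j$ for all $k<j$. Set $\omega_j:=c_j(Ax_j-b_j)$.
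2. Set $u_j:=g_{v_j}(y,\omega_j)+\kappa\zeta_j$, where $g_{v_j}$ acts coordinatewise and $\zeta_j$ is a fresh standard Gaussian vector.
3. Set $R_j:=A^*u_j+NJ_jc_jx_j$ and $Y_j:=J_jR_j\big/\big((J_j+\kappa^2)\sqrt{r_jD}\big)$.
4. Normalize $\eta_h(Y_j)$ to a unit vector $\tilde x$, stopping if it is zero. On a fresh block, compute $\hat c:=(n_0J(1))^{-1}\sum_i g_1(y_i,0)\langle A_i,\tilde x\rangle$.
5. If $\hat c\le c_{j+1}$, stop. Otherwise set $\theta:=c_{j+1}/\hat c$ and $x_{j+1}:=\theta\tilde x+\sqrt{1-\theta^2}\,e$, where $e\perp\tilde x$ is a uniformly random unit vector.

The output is $\hat x:=c_jx_j$ for the last $x_j$ defined. For fixed parameters, this takes polynomially many arithmetic operations and evaluations of the scalar functions $g_v$.

### 4.3 Optimality

**Theorem 4.1.** *Suppose that (A1)–(A4) hold. Then, uniformly in $x$:*

*(i) $\mathrm{MMSE}_n-v_n^*\to0$.*

*(ii) For every $\varepsilon\in(0,1)$ there are $T,\kappa,h$, depending only on $\varepsilon$, $\alpha$ and the channel, such that*
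$$\mathbb E\|\hat x-x\|^2\le\mathrm{MMSE}_n+\varepsilon+o(1).$$

Revealing the spectrum can only lower a Bayes risk. Averaging (ii) over the spectrum therefore gives the following.

**Corollary 4.1.** *For every sequence of rotation-invariant priors on the unit sphere of $\mathbb M$, the risk of the same algorithm exceeds the Bayes risk by at most $\varepsilon+o(1)$.*

### 4.4 Comparison with Other Approaches

Xu et al. (2025) is the closest earlier work. They identify the Bayes risk for $\alpha$ outside a countable set, under convexity assumptions on the prior that exclude, for example, random projections. Theorem 4.1 removes both restrictions and adds an algorithm. Their result is more general in other directions: it allows channels that are not log-concave, and some non-Gaussian measurements. Nguyen et al. (2026) transfer the analysis of message passing from Gaussian to rank-one measurements, which is a separate question from its optimality.

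Steps 1–3 are a variant of the generalized approximate message passing of Rangan (2011). We analyze them by the conditioning technique of Bolthausen (2014) and Bayati and Montanari (2011). The lower bound adapts the area argument of Montanari and Tse (2006). The identity (A.5) below is classical in the theory of Calogero–Moser systems (Olshanetsky and Perelomov, 1983).

## 5 Examples

Assumption (A4) covers additive noise with a log-concave density, the logistic and probit models, sign measurements, and quantization into finitely many intervals.

For Gaussian noise of variance $\sigma^2$, one has $J(v)=1/(v+\sigma^2)$. Let $d_n$ be the dimension of the set of rotations of $x$. In the symmetric case with eigenvalue multiplicities $m_1,m_2,\dots$, it equals $(n^2-\sum_i m_i^2)/2$.

**Corollary 5.1.** *For this channel, if $\limsup d_n/D\le d<\alpha$, then $\limsup v_n^*\le\sigma^2d/(\alpha-d)$.*

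For instance, suppose that $x$ is symmetric with two unknown eigenvalues of equal multiplicity. For any $\alpha>1/2$, it can be recovered to any fixed accuracy from noiseless measurements: add a little artificial noise and run the algorithm.

## 6 Conclusion

For rotation-invariant priors and log-concave channels, matrix sensing has no hard phase, and ignorance of the spectrum costs nothing asymptotically. Both facts follow from the way nonlinear shrinkage orders the eigenvalues.

The results assume Gaussian measurements and a known signal norm. They make no claim about channels such as phase retrieval. We have not optimized the dependence on $\varepsilon$, and we report no simulations.

## A Mathematical Proofs

We use four standard facts.

- **(F1)** Von Neumann's inequality $\langle Y,\tilde Y\rangle\le\langle\lambda(Y),\lambda(\tilde Y)\rangle$ holds, so $\lambda$ is 1-Lipschitz. By the Gaussian Poincaré inequality, each $\lambda_i(tx+Z)$ has variance at most one.
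- **(F2)** The image of Lebesgue measure under $\lambda$ has density $c_{\mathbb M}e^W$ on $\mathcal C$, for a constant $c_{\mathbb M}$. Where $\lambda(Y)$ is interior to $\mathcal C$, a smooth function $\psi\circ\lambda$ has gradient $[\nabla\psi]_Y$ and Laplacian $\Delta\psi+\langle\xi,\nabla\psi\rangle$.
- **(F3)** Let $\vartheta$ be square-integrable, and let $Z$ be standard Gaussian and independent of $(\vartheta,B)$. The derivative in $\tau$ of $I(\vartheta;\sqrt\tau\vartheta+Z\mid B)$ is half the minimum mean squared error given $(\sqrt\tau\vartheta+Z,B)$. For scalar $\vartheta$, the derivative of that error is minus the expected square of the posterior variance (Guo et al., 2005, 2011).
- **(F4)** A density proportional to a log-concave function times the $N(\omega,v)$ density has variance at most $v$ (Brascamp and Lieb, 1976).

For $Y=tX+Z$, put $\bar Z:=\mathbb E[Z\mid Y]$ and
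$$\mathcal I(t):=\mathbb E\|\bar Z\|^2,\qquad \mathcal E_h(t):=\mathbb E\|F_h(Y)\|^2 .$$
Then $D-\mathcal I(t)=t^2M_n(t^2/D)$. By invariance, the law of $\lambda(Y)$ and the risk of $\eta_h$ do not change when $X$ is replaced by $x$.

The density $\pi$ of $Y$ is invariant, and $\nabla\log\pi=-\bar Z$. Up to a constant, $\log\pi(Y)=\Lambda(Y)-\|Y\|^2/2$, where $\Lambda(Y):=\log\mathbb E_Xe^{t\langle X,Y\rangle}$ is convex.

**Proof of Theorem 2.1.** The function $Q$ is Lipschitz. By first-order perturbation theory, $dQ/dt$ is the expected diagonal of $U'XV$. We have $\mathbb E[tX\mid Y]=\nabla\Lambda(Y)$. Writing $\Lambda_0(p):=\Lambda(\operatorname{Diag}p)$ and conditioning on $Y$ gives
$$t\,dQ/dt=\mathbb E\,\nabla\Lambda_0(\lambda(Y)).$$
Let $\Pi$ be the reflection in the hyperplane $\ell=0$. It is a permutation, or a signed permutation in the rectangular case, so $\Lambda_0\circ\Pi=\Lambda_0$. By convexity,
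$$0\le\langle\nabla\Lambda_0(\lambda)-\nabla\Lambda_0(\Pi\lambda),\lambda-\Pi\lambda\rangle=4\,\ell(\nabla\Lambda_0(\lambda))\,\ell(\lambda)/|\ell|^2 .$$
Since $\ell(\lambda(Y))>0$ almost surely, $\ell(dQ/dt)\ge0$. ∎

**Lemma A.1.** *Let $\varphi_h(Y):=\max_{p\in\Omega}\{W(p)-|p-\lambda(Y)|^2/(2h)\}$.*

*(i) The map $f_h$ is $(1/h)$-Lipschitz on $\mathbb R^m$, and $|f_h(\lambda)|\le|\xi(\lambda)|$ on $\Omega$.*

*(ii) We have $\|F_h\|^2\le D/h$, and $\varphi_h$ is $\sqrt{D/h}$-Lipschitz with gradient $F_h$ almost everywhere. For all $Y,\tilde Y$,*
$$\langle F_h(Y),Y\rangle=D-m-h\|F_h(Y)\|^2, \tag{A.1}$$
$$\varphi_h(\tilde Y)\ge\varphi_h(Y)+\langle F_h(Y),\tilde Y-Y\rangle-\|\tilde Y-Y\|^2/(2h). \tag{A.2}$$

*(iii) For $u>0$,*
$$\mathbb E\langle Z,F_h(tx+uZ)\rangle\ge u\big(\mathbb E\|F_h(tx+uZ)\|^2-m/h\big). \tag{A.3}$$

*Proof.* Write $p=p_h(\lambda)$ and $f=f_h(\lambda)$. The first-order condition is $p-\lambda=hf$. Hence $p$ is smooth in $\lambda$, with Jacobian $(I-h\nabla^2W)^{-1}$, and the symmetric Jacobian of $f$ has eigenvalues in $[-1/h,0]$. For $\lambda\in\Omega$, concavity gives $\langle\xi(\lambda)-\xi(p),\lambda-p\rangle\le0$, that is,
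$$\langle\xi(\lambda),f\rangle\ge|f|^2. \tag{A.4}$$
This proves (i).

The identity $\langle\xi(p),p\rangle=D-m$ gives (A.1). For $\lambda\in\mathcal C$, we have $\langle f,\lambda\rangle=\sum_\ell\ell(\lambda)/\ell(p)\ge0$, so $|f|^2\le D/h$. The maximum defining $\varphi_h$ has gradient $f$ in $\lambda$, which gives the Lipschitz bound.

If $\lambda\in\mathcal C$, then $p\in\mathcal C$. This needs an argument only for nonsymmetric square matrices, where replacing $p_1$ by $|p_1|$ does not worsen the objective. By (F1), therefore,
$$h\varphi_h(Y)+\|Y\|^2/2=\max_{B:\lambda(B)\in\Omega}\{\langle B,Y\rangle-\|B\|^2/2+hW(\lambda(B))\},$$
with maximizer $B=[p]_Y$. This is a convex function with subgradient $[p]_Y$, which proves (A.2).

Consequently, the distributional Laplacian of $\varphi_h$ has a nonnegative singular part. By (F2) and (A.4), its density is at least $|f|^2-m/h$. Gaussian integration by parts gives (A.3). ∎

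**Lemma A.2.** *If $\ell(c)\ge0$ for all $\ell\in\mathcal L$, then $|f_{h'}(\lambda+c)|\le(1+h/h')|f_h(\lambda)|$ for all $h,h'>0$.*

*Proof.* In the symmetric case, $\xi_i=\sum_{j\ne i}(p_i-p_j)^{-1}$. In the rectangular case, $\xi_i=(n-m)/p_i+\sum_{j\ne i}2p_i/(p_i^2-p_j^2)$. Expand $|\xi|^2$. Terms with three distinct indices cancel, because second divided differences of affine functions vanish. Mixed terms containing $n-m$ cancel by antisymmetry. What remains in the two cases is, respectively,
$$2\sum_{i<j}\frac1{(p_j-p_i)^2}\qquad\text{and}\qquad\sum_i\frac{(n-m)^2}{p_i^2}+2\sum_{i<j}\Big[\frac1{(p_j-p_i)^2}+\frac1{(p_j+p_i)^2}\Big]. \tag{A.5}$$
Thus $|\xi|$ decreases when gaps widen. For $q:=p_h(\lambda)+c$, this gives $|\xi(q)|\le|f_h(\lambda)|$. By Lemma A.1(i),
$$|f_{h'}(\lambda+c)|\le|f_{h'}(q)|+|q-\lambda-c|/h'\le|f_h(\lambda)|+h|f_h(\lambda)|/h'.\qquad∎$$

**Lemma A.3.** *For $n^{-3/8}\le h\le1$ and $0<t\le t'$,*
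$$\mathcal I(t')-Ch^{1/3}D\le\mathcal E_h(t)\le\mathcal I(t)+2m/h .$$

*Proof.* By (A.3), $\mathcal I\ge2\mathbb E\langle\bar Z,F_h\rangle-\mathcal E_h\ge\mathcal E_h-2m/h$. This is the upper bound, and it gives $\mathcal E_h\le CD$. The lower bound takes three steps.

*Step 1: entropy.* Let $\operatorname{Ent}$ denote differential entropy. We claim that, for every $t$,
$$|\operatorname{Ent}(Y)-\mathbb E\varphi_h(Y)-\log c_{\mathbb M}|\le ChD. \tag{A.6}$$
By (F2), $\operatorname{Ent}(Y)=\operatorname{Ent}(\lambda(Y))+\mathbb EW(\lambda(Y))+\log c_{\mathbb M}$. Here $\operatorname{Ent}(\lambda(Y))\le Cm$ by (F1), and $W\circ\lambda\le\varphi_h$. This proves one side.

For the other side, fix $Y$, and let $p:=p_h(\lambda(Y))$ and $a:=h\|F_h(Y)\|+1$. The set $\mathcal B:=\{c\in\mathcal C:|c|\le1\}$ has volume at least $m^{-3m/2}$. For $c\in\mathcal B$, we have $W(p+c)\ge W(p)\ge\varphi_h(Y)$ and $\|[p+c]_Y-Y\|\le a$. Convexity of $\Lambda$ then gives
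$$\pi([p+c]_Y)\ge\pi(Y)\exp(-a\|\bar Z\|-a^2/2).$$
The density of the spectrum integrates to at most one over $p+\mathcal B$. Therefore
$$-\log\pi(Y)\ge\log c_{\mathbb M}+\varphi_h(Y)-\tfrac32m\log m-a\|\bar Z\|-a^2/2 .$$
Take expectations. Since $\mathcal I\le D$, $\mathcal E_h\le CD$, and $m\log m+\sqrt D\le ChD$, the claim follows.

*Step 2: averaging.* By (F3) and (A.1),
$$\frac{d}{d\log t}\big[\mathbb E\varphi_h(Y)-\operatorname{Ent}(Y)\big]=\mathcal I-\mathbb E\langle\bar Z,F_h\rangle-m-h\mathcal E_h\ge\tfrac12(\mathcal I-\mathcal E_h)-ChD .$$
By (A.6), the integral of $\mathcal I-\mathcal E_h$ with respect to $\log t$, over any interval of length at most one, is at most $ChD$.

Put $w:=h^{1/3}$, and apply this with $h':=w^2$ in place of $h$. It yields $t''\in[t',t'e^w]$ with
$$\mathcal I(t'')\le\mathcal E_{h'}(t'')+CwD .$$
Since $(D-\mathcal I(t))/t^2$ is nonincreasing, we also have $\mathcal I(t')\le\mathcal I(t'')+2wD$.

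*Step 3: comparison.* By (F1) and Lemma A.1(i), $\mathcal E_h(t)^{1/2}$ differs from $|f_h(Q(t))|$ by at most $\sqrt m/h\le Cw\sqrt D$. The same holds for $h'$ and $t''$. Theorem 2.1 and Lemma A.2 give
$$|f_{h'}(Q(t''))|\le(1+w)|f_h(Q(t))| .$$
Hence $\mathcal E_{h'}(t'')\le\mathcal E_h(t)+CwD$. Combine this with Step 2. ∎

**Proof of Theorems 2.2 and 3.1.** With $h=n^{-3/8}$, Lemma A.3 gives $\mathcal I(t')\le\mathcal I(t)+Cn^{-1/8}D$, which is Theorem 2.2. By (A.3) and Lemma A.3,
$$\mathbb E\|Z-F_h(Y)\|^2\le D-\mathcal E_h(t)+2m/h\le D-\mathcal I(t)+Ch^{1/3}D .$$
Dividing by $t^2$ gives Theorem 3.1. ∎

**Lemma A.4.** *There is an absolute constant $C_1$ with the following property. For each fixed $h\in(0,1]$ there is $\rho>0$ such that, for $t=\sqrt{rD}$,*
$$\sup_{\|\Delta\|\le\rho\sqrt D}\|\eta_h(tx+Z+\Delta)/t-x\|^2\le M_n(r)+C_1h^{1/3}/r$$
*with probability tending to one, uniformly in $x$ and $r$.*

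*Proof.* Fix a small $\gamma>0$. Let $\rho:=\gamma^2$ and $Y:=tx+Z$. Constants in $O_h$ depend only on $h$.

By Lemma A.1, both $\|F_h\|^2$ and $\varphi_h$ are $O_h(\sqrt D)$-Lipschitz, so their values at $Y$ have variance $O_h(D)$. With probability tending to one, therefore, $\|Z\|^2\le(1+\gamma)D$ and
$$\|F_h(Y+\Delta)\|^2\le\mathcal E_h(t)+O_h(\gamma D)$$
for all admissible $\Delta$. On this event, (A.2) at $Y+\Delta$ gives
$$\gamma\langle Z,F_h(Y+\Delta)\rangle\ge\varphi_h(Y)-\varphi_h(Y-\gamma Z)-O_h(\gamma^2D).$$
The difference on the right has variance $O_h(D)$. By (A.3), its mean is
$$\int_{1-\gamma}^1\mathbb E\langle Z,F_h(tx+uZ)\rangle\,du\ge\gamma\mathcal E_h(t)-O_h(\gamma^2D+m).$$
Hence, with probability tending to one,
$$\|Z+\Delta-F_h(Y+\Delta)\|^2\le D-\mathcal E_h(t)+O_h(\gamma D)$$
for all admissible $\Delta$. Take $\gamma$ small in terms of $h$, and apply Lemma A.3. ∎

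**Proof of Lemma 4.1.** Let $s^2:=\operatorname{Var}(z\mid y,\omega)$. By (F4), $0<s^2\le v$. Since $\partial_\omega g_v=(s^2/v-1)/v$, the Lipschitz claim follows.

Observing $\omega$ is equivalent to observing $z$ in Gaussian noise at signal-to-noise ratio $\tau=1/v-1$. Also, $K=1-\mathbb Es^2/v$. By (F3),
$$\frac{dJ}{d\tau}=\mathbb E(1-s^2/v)^2,\qquad\frac{dK}{d\tau}=-\mathbb E[s^2(1-s^2/v)],\qquad\frac{dH}{dv}=\frac J2 .$$
So $J\ge J(1)>0$. Then $K>0$, so $s^2<v$ with positive probability, and $K$ is strictly increasing in $v$.

Finally, $H(v)=I(z;y)-I(\omega;y)\to0$ as $v\to0$, by lower semicontinuity of mutual information. Thus $\int_0^1K(v)\,dv/v<\infty$, which forces $K(0+)=0$. ∎

**Lemma A.5.** *Let $A$ be standard Gaussian and independent of a $\sigma$-field $\mathcal F$, and let $z:=Ax$. Suppose that $Ax_0,A^*u_0,Ax_1,A^*u_1,\dots$ are computed in turn, a bounded number of times, with $\|x_j\|=1$. Each query is a function of $\mathcal F$, $z$ and the earlier answers.*

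*Let $x,e_0,e_1,\dots$ and $q_0,q_1,\dots$ be the Gram–Schmidt vectors of $x,x_0,x_1,\dots$ and $u_0,u_1,\dots$, completed arbitrarily in case of linear dependence. Then there are independent standard Gaussians $a_k\in\mathbb R^N$ and $G_k\in\mathbb M$, independent of $(\mathcal F,z)$, such that*
$$Ax_j=\gamma_j+\sum_{k<j}\langle x_j,G_k\rangle q_k+O_P(1),\qquad\gamma_j:=\langle x_j,x\rangle z+\sum_{k\le j}\langle x_j,e_k\rangle a_k,$$
$$A^*u_j=\Gamma_j+\langle u_j,z\rangle x+\sum_{k\le j}\langle u_j,a_k\rangle e_k+O_P(|u_j|),\qquad\Gamma_j:=\sum_{k\le j}\langle u_j,q_k\rangle G_k .$$

*Proof.* Put $\mathcal V_k:=\operatorname{span}(x,e_0,\dots,e_k)$ and $\mathcal U_k:=\operatorname{span}(q_0,\dots,q_k)$. Given the past, the compression of $A$ to the orthogonal complements of the earlier queries is standard Gaussian.

Hence the projection of $Ae_k$ on $\mathcal U_{k-1}^\perp$ is conditionally standard Gaussian. Add an independent standard Gaussian in $\mathcal U_{k-1}$ to obtain $a_k$. In the same way, obtain $G_k$ from the projection of $A^*q_k$ on $\mathcal V_k^\perp$. The added parts have norm $O_P(1)$.

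By construction, $\langle Ae_k,q_i\rangle$ equals $\langle G_i,e_k\rangle$ for $i<k$ and $\langle a_k,q_i\rangle$ for $i\ge k$. Also $\langle Ax,q_i\rangle=\langle z,q_i\rangle$. Expand $x_j$ and $u_j$ in the two bases. The resulting expressions differ from those stated only through the added parts. ∎

**Proof of Theorem 4.1.** It suffices to take an arbitrary sequence of signals and prove the claims along a further subsequence of any subsequence.

*Step 1: the limiting equation.* Choose a subsequence along which $M_n$ converges at all positive rationals. The limit $M$ is nonincreasing, and $rM(r)$ is nondecreasing by Theorem 2.2. So $M$ extends continuously to $(0,\infty)$, and the convergence is locally uniform. Moreover, either $M\equiv0$ or $M>0$ everywhere.

For $s\ge0$, write $r(v):=\alpha J(v)+s$. If $M>0$, then
$$\frac{M(r(v))}{v}=\frac{r(v)M(r(v))}{\alpha K(v)+sv}$$
is continuous and strictly decreasing, from $+\infty$ to a value at most one. It therefore equals one at a unique point $v^*(\alpha,s)$, which is continuous and nonincreasing in both arguments. If $M\equiv0$, put $v^*:=0$. In both cases, $v_n^*\to v^*(\alpha,0)$.

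With $K(0):=0$, let
$$\delta_0:=\min_{\varepsilon\le v\le1}v\Big(1-\max\Big\{\frac{K(v-\varepsilon)}{K(v)},\frac{v-\varepsilon}{v}\Big\}\Big)\in(0,\varepsilon].$$
Comparing the ratio above at $v$ and at $v^*$ gives
$$M(r(v))\le v-\delta_0\qquad\text{whenever }v\ge v^*(\alpha,s)+\varepsilon. \tag{A.7}$$
Choose $\delta:=1/T\le\delta_0/4$, then $\kappa^2\le\delta J(1)$ and $C_1h^{1/3}\le\delta\alpha J(1)/2$. None of these choices depends on $M$.

*Step 2: the algorithm.* For later use, we allow side information $S_s:=sDx+\sqrt{sD}\,Z_0$, with $Z_0$ an independent standard Gaussian. In that case, replace $Y_j$ by
$$\big(J_jR_j/(J_j+\kappa^2)+S_s\big)\big/\sqrt{(r_j+s)D}.$$
The actual algorithm is the case $s=0$.

The estimate $\hat c$ is conditionally unbiased for $\langle\tilde x,x\rangle$, with variance $O(1/n_0)$. So every $x_j$ that gets defined satisfies
$$\langle x_j,x\rangle=c_j+o_P(1). \tag{A.8}$$
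Let $j^*$ be the first index with $v_j<v^*(\alpha,s)+\varepsilon$. We show by induction on $j<j^*$ that $x_{j+1}$ is defined with probability tending to one, and that
$$R_j=NJ_jx+\Gamma_j+o_P(N),\qquad|u_j|^2/N=J_j+\kappa^2+o_P(1). \tag{A.9}$$
We apply Lemma A.5, with all randomness other than $A$ placed in $\mathcal F$. If the algorithm stops early, continue with arbitrary queries.

Let $b:=\sum_{k<j}\langle x_j,G_k\rangle q_k$. Then $\langle b,u_k\rangle=\langle x_j,\Gamma_k\rangle$ for $k<j$. By (A.8) and the induction hypothesis, $\langle b_j-b,u_k\rangle=o_P(N)$.

Because of $\zeta_k$, each $u_k$ is at distance at least $\kappa\sqrt N/2$ from the span of its predecessors, with probability tending to one. So the Gram matrix of the $u_k/\sqrt N$ has an inverse that is bounded in probability. It follows that $b_j-b=o_P(\sqrt N)$ and $\omega_j=c_j\gamma_j+o_P(\sqrt N)$. By Lemma 4.1,
$$u_j=g_{v_j}(y,c_j\gamma_j)+\kappa\zeta_j+o_P(\sqrt N).$$

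The rows of $(y,z,a_0,\dots,a_j,\zeta_j)$ are i.i.d. The vector $\gamma_j$ is a unit-norm linear combination of $z,a_0,\dots,a_j$. Since $g_{v_j}$ is Lipschitz in $\omega$, the law of large numbers holds uniformly over the coefficients of that combination, and the limits are continuous in them.

By (A.8), the coefficient of $z$ tends to $c_j$. At that value, a row of $(y,z,c_j\gamma_j)$ has the law of $(y,z,\omega)$ in Section 4.1 with $v=v_j$. Under that law,
$$\mathbb Eg_v^2=J(v),\qquad\mathbb E[g_v\mid\omega]=0,\qquad\mathbb E[g_vz]=vJ(v).$$
Furthermore, $g_v$ is independent of Gaussian directions orthogonal to both $z$ and $\gamma_j$. These relations give the second part of (A.9) and
$$\langle u_j,z\rangle x+\sum_{k\le j}\langle u_j,a_k\rangle e_k=NJ_j(x-c_jx_j)+o_P(N).$$
Lemma A.5 now gives the first part of (A.9).

Consequently,
$$Y_j=\sqrt{(r_j+s)D}\,x+\tilde Z+o_P(\sqrt D),$$
where $\tilde Z$ is a unit-norm linear combination of $Z_0,G_0,\dots,G_j$ with random coefficients. Replace the coefficients by the nearest point of a sufficiently fine fixed finite net. With probability tending to one, this moves $\tilde Z$ by at most $\rho\sqrt D/2$.

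Apply Lemma A.4 at each point of the net. Since $r_j\ge\alpha J_j/(1+\delta)\ge\alpha J(1)/2$, the rescaled estimate $\eta_h(Y_j)/\sqrt{(r_j+s)D}$ has squared error at most $M(r_j+s)+\delta+o(1)$, with probability tending to one. By the monotonicity of $rM(r)$ and (A.7),
$$M(r_j+s)+\delta\le M(\alpha J_j+s)+2\delta\le v_{j+1}-\delta .$$
Hence $\langle\tilde x,x\rangle\ge\sqrt{c_{j+1}^2+\delta}-o_P(1)$, and the test in step 5 is passed. This completes the induction.

By (A.8), the output $c_jx_j$ has squared error $v_j+o_P(1)$. Its index satisfies $j\ge j^*$ with probability tending to one. Since the loss is bounded,
$$\limsup\mathbb E\|\hat x-x\|^2\le v^*(\alpha,s)+\varepsilon. \tag{A.10}$$

*Step 3: the lower bound.* Replace $x$ by $X$, and let $N$ again denote the full sample size. Let $\mathcal D_i$ be the first $i$ observations, and let $E_n(s)$ be the Bayes risk given $(\mathcal D_N,S_s)$. Then $E_n(0)=\mathrm{MMSE}_n$. As $\varepsilon$ is arbitrary, (A.10) gives
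$$\limsup E_n(s)\le v^*(\alpha,s). \tag{A.11}$$
If $M\equiv0$, we are done, so assume that $M>0$.

Fix $\beta\in(0,\alpha)$ and $i=\lfloor\beta D\rfloor$. Run the algorithm on $\mathcal D_i$ with $s=0$ to obtain $x_{j^*}$, defined arbitrarily on failure. Put $\gamma:=\langle A_{i+1},x_{j^*}\rangle$. The response $y_{i+1}$ depends on everything else only through $\langle A_{i+1},X\rangle\sim N(0,1)$. So data processing gives
$$I(X;A_{i+1},y_{i+1}\mid\mathcal D_i)\le I(z;y)-I(\gamma;y_{i+1}).$$
By (A.8) and lower semicontinuity, the limit superior of the right side is at most $H(v_{j^*})$. Let $\varepsilon\to0$. The increments are bounded by $I(z;y)$, so the chain rule and Fatou's lemma give
$$\limsup\frac{I(X;\mathcal D_N)}{D}\le\int_0^\alpha H(v^*(\beta,0))\,d\beta. \tag{A.12}$$
On the other hand, $I(X;\mathcal D_N,S_{\bar s})\ge I(X;S_{\bar s})$ for every $\bar s>0$. By (F3), this reads
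$$\frac{2I(X;\mathcal D_N)}{D}+\int_0^{\bar s}E_n(s)\,ds\ge\int_0^{\bar s}M_n(s)\,ds. \tag{A.13}$$

Now put $v:=v^*(\beta,s)$, $r:=\beta J(v)+s$, and
$$\Phi(\beta,s):=2\beta H(v)+\int_0^rM-(r-s)v .$$
Follow the path from $(0,0)$ to $(\alpha,0)$ to $(\alpha,\bar s)$. Along it, $v$ and $r$ are continuous and monotone. The chain rule for Stieltjes integrals, with $2H'=J$ and $M(r)=v$, gives
$$d\Phi=2H(v)\,d\beta+v\,ds .$$
At the start of the path, $\Phi\to0$. At its end, $M(u)\le1/u$ gives
$$\Phi(\alpha,\bar s)-\int_0^{\bar s}M\le2\alpha H(v)+\log(r/\bar s).$$
This bound tends to zero as $\bar s\to\infty$. Indeed, $v\le1/\bar s$ and $\bar s/r=1-\alpha K(v)/(rM(r))$, where $K(v)\to0$ and $rM(r)\ge M(1)>0$.

Together with (A.12) and (A.13), this shows that
$$\liminf_n\int_0^{\bar s}E_n(s)\,ds\ge\int_0^{\bar s}v^*(\alpha,s)\,ds-o(1)\qquad\text{as }\bar s\to\infty .$$
Fix $s_0>0$. Apply (A.11) and Fatou's lemma on $[s_0,\bar s]$, and let $\bar s\to\infty$. Since $E_n$ is nonincreasing,
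$$\liminf_n\mathrm{MMSE}_n\ge\liminf_n\frac1{s_0}\int_0^{s_0}E_n(s)\,ds\ge\frac1{s_0}\int_0^{s_0}v^*(\alpha,s)\,ds .$$
Letting $s_0\to0$ and using (A.11) proves (i). Part (ii) then follows from (A.10). ∎

**Proof of Corollary 5.1.** For fixed $n$, the rotations of $x$ form a compact smooth manifold of dimension $d_n$. The nearest-point projection of $X+Z/t$ on it has error at most $2\|Z\|/t$. As $t\to\infty$, $t$ times its error converges to the tangential part of $Z$. Dominated convergence gives $\limsup_{r'\to\infty}r'M_n(r')\le d_n/D$.

By Theorem 2.2, every subsequential limit $M$ satisfies $rM(r)\le d$. At a positive fixed point, therefore, $\alpha v/(v+\sigma^2)=rM(r)\le d$. Solving for $v$ gives the claim. ∎
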